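\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linktocpage=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\mathbb G}
\newcommand{\Fam}{\mathfrak F}
\newcommand{\Bx}{\mathfrak B}
\newcommand{\has}{\mathfrak h}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
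\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Res}{Res}

\title{Fields of odd degree with class group of any given $2$-rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Cohen--Lenstra--Martinet--Malle heuristics predict that, in each odd degree $n\ge3$, every integer $k\ge0$ is the $2$-rank of the class group of infinitely many $S_n$-fields. The published cases are $k=0$, and $k=1$ for cubic fields. We prove the prediction for every $k$, in every signature, for all odd $n$ that are large in terms of $k$. The fields we find have $2$-class group exactly $(\Z/2\Z)^k$.

We do this by bounding the average size of the $2$-torsion in the class group over a thin family of binary forms with $k+1$ prescribed values. That requires counting pairs of integral symmetric matrices on an intersection of $k+1$ determinantal hypersurfaces. The main new tool is a theorem which controls, with polynomial bounds, the Gowers norms of functions built from matrices of fixed determinant by their Fourier coefficients.
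\end{abstract}

\tableofcontents

\section{Introduction}

Gauss's genus theory reads off the $2$-rank of the narrow class group of a quadratic field from its discriminant. One consequence is that every $2$-rank occurs for infinitely many quadratic fields. For $S_n$-fields of odd degree, genus theory says nothing about the prime $2$, and the corresponding statement has been open. Rank $0$ is understood.

\begin{thm}[Bhargava \cite{Bh}, Ho--Shankar--Varma \cite{HSV}]
In every odd degree $n\ge3$ and every signature, infinitely many $S_n$-fields have odd class number.
\end{thm}

Siad \cite{S1,S2} found such fields among monogenic fields and took up the case of even degree; see also Swaminathan \cite{Sw}. For positive rank in odd degree we know of one published result.

\begin{thm}[Bhargava--Shankar--Siad--Swaminathan \cite{BSSS}]
Infinitely many cubic fields have class group of $2$-rank exactly $1$.
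\end{thm}

In this paper we obtain every rank.

\begin{thm}\label{exist}
For each $k\ge1$ there is an $n_0(k)$ with the following property. For every odd $n\ge n_0(k)$ and every signature $(r_1,r_2)$, there are infinitely many $S_n$-fields $K$ of degree $n$ and signature $(r_1,r_2)$ with
\[\Cl(K)[2^\infty]\cong(\Z/2\Z)^k .\]
For large $X$, the number of them with absolute discriminant less than $X$ is $\gg X^{(n-k-2)/(2n-2)}$.
\end{thm}

\subsection{Class group heuristics}
The heuristics of Cohen--Lenstra, Cohen--Martinet and Malle \cite{CL,CM,Ma} give each $2$-rank positive probability among $S_n$-fields of fixed odd degree and signature. Two kinds of results bear on this. Explicit constructions, such as Nakano's \cite{Na}, produce thin families in which the rank is \emph{at least} a given number. The geometry of numbers bounds the average of $|\Cl(K)[2]|$ from \emph{above}, but over large families, such as those cut out from all binary forms or all monic polynomials by congruence conditions \cite{HSV,S1,S2,Sw}. To pin down the rank one needs both kinds of information for a single family.

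Shankar--Siad--Swaminathan \cite{SSS} achieved this for binary cubic forms with two prescribed values. The observation that such a family yields an exact rank is due to \cite{BSSS}, and we follow that plan. With two prescribed values the relevant orbits lie on a product of symmetric varieties, where integral points can be counted by dynamics \cite{DRS,EM}. Rank $k$ requires $k+1$ prescribed values, and this structure is then no longer available.

\subsection{Preliminary definitions}
An irreducible integral binary form $f$ of degree $n$ defines a field $K_f=\Q(\theta)$, where $f(\theta,1)=0$. It is an \emph{$S_n$-field} if its normal closure has Galois group $S_n$. We write $f(a)$ for $f(a,1)$, and $f'$ for the derivative of $f(x,1)$. Throughout,
\[n=2n'+1,\qquad N=n(n+1)/2,\qquad r=r_1+r_2-1,\]
and $V\cong\Z^N$ is the group of integral symmetric $n\times n$ matrices. We put $e(x)=e^{2\pi ix}$ and use $\E$ for averages. Our family $\Fam(T)$ is described in Definition~\ref{family}. It consists of about $T^{n(n-k)}$ forms with coefficients of size $T^n$, whose values at $k+1$ fixed points are prescribed even powers of a fixed prime.

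\subsection{Outline of the results}
Theorem~\ref{exist} is a consequence of the following average bound.

\begin{thm}[Main theorem]\label{main}
Let $k\ge1$, let $n\ge n_0(k)$ be odd, and fix a signature. Every $f\in\Fam(T)$ defines an $S_n$-field of that signature whose class group has $(\Z/2\Z)^k$ as a direct summand. As $T\to\infty$, after a proportion $o(1)$ of the family is removed,
\[\operatorname{Avg}\,|\Cl(K_f)[2]|\le 2^k\left(1+\frac{3}{2^{(n-1)/2}}\right)+o(1).\]
\end{thm}

\begin{rem}
The family is thin, so we do not prove that a positive proportion of all binary forms give rank $k$. Nor do we treat groups that are not elementary abelian. The number $n_0(k)$ given by the proof is very large, and we have not computed it.
\end{rem}

\subsection{Strategy}
As in Wood's parametrisation \cite{Wo}, the $2$-torsion classes give $\SL_n(\Z)$-orbits of pairs $(A,B)\in V^2$ with $\det(xA-yB)=f$. So we must count solutions of
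\[\det(a_iA-B)=c_i\qquad(0\le i\le k)\]
with entries of size $T$. We regard these as linear patterns of length $k+1$ in the additive group $V$. Each term has to lie in a set of density about $T^{-n}$. This is polynomially sparse, but it is a small power of the size $T^N$ of the ambient box when $n$ is large.

Such patterns are governed by Gowers norms. The losses in the general inverse theory are too large at this density, so we prove a special inverse theorem (Theorem~\ref{lowering}). It rests on the fact that a matrix of determinant $c_i$ factors as $gwg^t$, with $w$ on any scale we choose. The proof adapts the degree lowering of Peluse and Peluse--Prendiville \cite{Pe,PP}, and one step is a simple form of concatenation \cite{TZ}.

Next, in the spirit of Green--Tao transference \cite{GT}, we replace the sparse sets by nearly bounded functions with almost the same Fourier transform (Theorem~\ref{model}). We build these explicitly from signed combinations of translates, a device akin to local decoding in \cite{KLP}. Repeating the replacement leaves functions of small period, which we identify by adelic equidistribution \cite{EMMV}. Hecke's theorem on the different, which also enters \cite{Sw}, lets us work with the maximal order of $K_f$ for every $f$. No squarefree sieve or tail estimate is needed.

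\subsection{Organisation of the paper}
Section~\ref{param} constructs the family and the orbits. Section~\ref{red} divides the fundamental domain into regions and deals with the deepest one. Section~\ref{deg} proves the inverse theorem. Section~\ref{cusp} constructs the bounded models and cuts off the rest of the cusp. Section~\ref{body} evaluates the main body as a product of local volumes, and Section~\ref{stat} completes the proofs.

We always take $n$ large in terms of $k$, and then $T$ large in terms of everything else. Constants implied by $\ll$ and $O(\cdot)$ may depend on all fixed data, including $n$, unless a subscript says otherwise.

\section{The parametrisations}\label{param}

\subsection{The family}
Put $a_i=8i$ for $0\le i\le k$, and let $\Pi=\prod_i(x-a_iy)$ and $\Delta_0=\prod_{i<j}(a_j-a_i)$. Fix a prime $\ell\equiv1\pmod{\Delta_0^2}$. By quadratic reciprocity, $-1$ and all the differences $a_i-a_j$ are squares modulo $\ell$.

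\begin{lem}
There is a separable real form $f_\infty$ of degree $n$ with exactly $r_1$ real roots, none in $[a_0,a_k]$, such that each $d_i=f_\infty(a_i)$ is a non-negative power of $\ell^4$.
\end{lem}
\begin{proof}
The map $(\rho_0,\dots,\rho_k)\mapsto(\sum_j\log|a_i-\rho_j|)_i$ has nonzero Jacobian, a Cauchy determinant, at any tuple of distinct reals outside $[a_0,a_k]$. So its image contains a ball. The same holds if each $\rho_j$ is replaced by a conjugate pair with small fixed imaginary part. One of $r_1,r_2$ is at least $n/3$. Vary $\lfloor n/(3k+3)\rfloor$ groups of roots of the corresponding kind and fix the other roots elsewhere. The vector $(\log|f(a_i)|)_i$ then fills a ball of radius $\gg_k n$, and so meets $(4\log\ell)\Z^{k+1}$. A generic choice of the summands keeps the roots distinct. Finally, multiply by a sign and a power of $\ell^4$.
\end{proof}

Let $T=\ell^{2t}$ with $t$ odd, and put $c_i=d_iT^n$. Let $\varphi\ge0$ be a smooth function on real forms with $\varphi(f_\infty)>0$, supported in a small neighbourhood of $f_\infty$. Let $p_1,p_2$ be the two primes following $\ell$. Let $S$ be the set of primes up to $z$, where $z\ge p_2$ is a constant to be chosen in Section~\ref{stat}.

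\begin{defn}\label{family}
The family $\Fam(T)$ consists of the integral binary forms $f$ of degree $n$, counted with weight $\varphi(f/T^n)>0$, that satisfy $f(a_i)=c_i$ for $0\le i\le k$ and the following \emph{conditions at $S$}.
\begin{enumerate}
\item Modulo $\ell$, the form $f$ is $\Pi$ times an irreducible form, $f'(a_0)$ is a square, and $f'(a_i)$ is a non-square for $i\ge1$.
\item Its factorisation type is $(1,n-1)$ modulo $p_1$ and $(2,n-2)$ modulo $p_2$.
\item It is irreducible modulo every other $p\in S$.
\end{enumerate}
We write $|\Fam(T)|$ for the total weight.
\end{defn}

The polynomial of degree at most $k$ with values $c_i$ is integral and congruent to $1$ modulo $\Delta_0$. Thus the equations $f(a_i)=c_i$ place $f$ in one residue class modulo $\Pi$, and this class is invertible modulo each $p\ne\ell$. By the prime polynomial theorem in progressions \cite[Ch.~4]{Ro}, the conditions at $S$ can be met once $n$ is large in terms of $k$. Hence $|\Fam(T)|\asymp T^{n(n-k)}$.

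\begin{prop}\label{forced}
For $f\in\Fam(T)$, the field $K_f$ is an $S_n$-field of signature $(r_1,r_2)$, and $(\Z/2\Z)^k$ is a direct summand of $\Cl(K_f)$. The class of the fractional ideal $\mathfrak j=(1,\theta)$ is a square.
\end{prop}
\begin{proof}
The Galois group is transitive and contains an $(n-1)$-cycle and a transposition, so it is $S_n$. The form $f$ is primitive, so $\Nm\mathfrak j=1/|f_0|$, where $f_0$ is its leading coefficient. The ideal $(\theta-a_i)\mathfrak j^{-1}$ is integral of norm $c_i$, and $a_i$ is a simple root of $f$ modulo $\ell$. Therefore
\[(\theta-a_i)=\mathfrak j\,\mathfrak l_i^{2n_i}\]
for a prime $\mathfrak l_i$ of degree one and the odd integer $n_i=v_\ell(c_i)/2$. This proves the last claim.

For $1\le i\le k$ put $\delta_i=(\theta-a_i)/(\theta-a_0)$. It generates the square of $\mathfrak c_i=\mathfrak l_i^{n_i}\mathfrak l_0^{-n_0}$. It is totally positive, and it is congruent to $1$ modulo $8$ because $\theta$ is a unit at $2$. So $\sqrt{\delta_i}$ defines a quadratic character $\chi_i$ of $\Cl(K_f)$. At $\mathfrak l_j$, the element $\theta-a_i$ is a square if $i\ne j$, and $\theta-a_j$ has the square class of $-c_j/f'(a_j)$. Hence $\chi_i(\mathfrak c_j)=-1$ exactly when $i=j$. The classes $\mathfrak c_j$ therefore generate a direct summand $(\Z/2\Z)^k$.
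\end{proof}

\subsection{Orbits of pairs of symmetric matrices}
For a square matrix $g$ write $g[M]=gMg^t$. This defines an action of $\SL_n$ on pairs $(A,B)$, which preserves $f_{A,B}=\det(xA-yB)$. If $f_{A,B}$ is irreducible, then the stabiliser in $\SL_n(\Q)$ is trivial, since $n$ is odd. In that case the adjugate $\adj(\theta A-B)$ is symmetric of rank one over $K_f$. The common square class $\delta(A,B)\in K_f^\times/K_f^{\times2}$ of its nonzero diagonal entries is an invariant of the orbit.

\begin{prop}\label{orbits}
For $f\in\Fam(T)$ there are $2^r|\Cl(K_f)[2]|$ orbits of $\SL_n(\Z)$ on $V^2$ with $f_{A,B}=f$ and pairwise distinct invariants $\delta$. For every pair in these orbits, the norm of $\delta$ lies in $(-1)^{n'}\Q^{\times2}$, and each row of $\adj(\theta A-B)$ is a $\Q$-basis of $K_f$.
\end{prop}
\begin{proof}
The class of the different $\mathfrak d$ is a square \cite[Theorem 176]{He}, and so is that of $\mathfrak j$. Consider the $\gamma\in K_f^\times/K_f^{\times2}$ for which $\gamma I^2\mathfrak j=\mathfrak d^{-1}$ for some fractional ideal $I$. They form a coset of the group of square classes with even valuation everywhere, which has order $2^{r+1}|\Cl(K_f)[2]|$. For a $\Z$-basis $\eta_i$ of $I$, the matrices
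\[A=(\Tr\gamma\eta_i\eta_j),\qquad B=(\Tr\gamma\theta\eta_i\eta_j)\]
are integral, and $|\det A|=1/\Nm\mathfrak j=|f_0|$. So $f_{A,B}=\pm f$. Replacing $\gamma$ by $-\gamma$ changes the sign, so half of the classes give $f$. If $\eta_i^*$ is the basis dual to $\eta_i$ under the trace, then
\[\adj(\theta A-B)_{ij}=f'(\theta)\gamma^{-1}\eta_i^*\eta_j^* .\]
Thus $\delta=f'(\theta)\gamma$. Its norm is $(-1)^{n'}$ times a square, because $\Nm\gamma=f_0/\disc(\eta_i)$ and $\Nm f'(\theta)=(-1)^{n'}f_0^n\disc(1,\theta,\dots,\theta^{n-1})$.
\end{proof}

\section{Reduction theory}\label{red}

\subsection{Averaging}
Over the support of $\varphi$, the group $\SL_n(\R)$ acts properly on real pairs, with finitely many orbits over each form. So there is a smooth compactly supported $\psi\ge0$ with $\int_{\SL_n(\R)}\psi(g^{-1}v)\,dg=\varphi(f_v)$ for every real pair $v$. Define $\Psi_g(A,B)$ to be $\psi(g^{-1}(A,B)/T)$ if $f_{A,B}$ satisfies the conditions at $S$, and $0$ otherwise.

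Let $\mathcal F$ be a fundamental domain for $\SL_n(\Z)\backslash\SL_n(\R)$ inside a Siegel set. Each $g\in\mathcal F$ is $\diag(\lambda_1,\dots,\lambda_n)$ times an element of a fixed compact set, with $\lambda_1\le\dots\le\lambda_n$ and $\prod\lambda_i=1$. A dyadic range of $\lambda$ has Haar measure $\ll\prod_{i<j}\lambda_i/\lambda_j$. On the support of $\Psi_g$, the $(i,j)$ entries are at most $C_0T\lambda_i\lambda_j$ for a constant $C_0$. Put
\[Z=\prod_i\max(\lambda_i,\lambda_i^{-1}),\qquad \mathcal N(\lambda)=\prod_{i\le j}\max\Big(1,\frac1{T\lambda_i\lambda_j}\Big)^2,\qquad \omega(\lambda)=\mathcal N(\lambda)\prod_{i<j}\frac{\lambda_i}{\lambda_j}.\]
The support of $\Psi_g$ contains $\ll T^{2N}\mathcal N(\lambda)$ integral pairs.

Let $\mathcal X_c$ be the set of $M\in V$ with determinant $c$ and rank $n-1$ modulo $\ell$. Write $M^\circ=(M_{ij}/\lambda_i\lambda_j)$. Define
\[F_i(M)=T^n\,W(M^\circ/T)\,1_{\mathcal X_{c_i}}(M),\]
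where $0\le W\le1$ is a fixed smooth compactly supported function that equals $1$ on a large ball. For functions $G_i$ on $V$ put
\[\Lambda_g(G_0,\dots,G_k)=T^{-2N}\sum_{A,B\in V}\Psi_g(A,B)\prod_{i=0}^kG_i(a_iA-B),\]
and abbreviate $\Lambda_g=\Lambda_g(F_0,\dots,F_k)$. If $f_{A,B}\in\Fam(T)$, then $a_iA-B\in\mathcal X_{c_i}$, since $a_i$ is a simple root modulo $\ell$. By unfolding, the weighted number of orbits over $\Fam(T)$ is
\begin{equation}\label{unfold}
T^{n(n-k)}\int_{\mathcal F}\Lambda_g\,dg .
\end{equation}

\subsection{The regions of the cusp}
Write $\lambda_i=(C_0T)^{-\alpha_i}$ and $K=k+2$.

\begin{lem}\label{regions}
There is a $\kappa_0>0$, depending only on $k$, such that if $\Lambda_g\ne0$ then $\alpha_i=O(1)$ for all $i$ and one of the following holds.
\begin{enumerate}
\item[(i)] $\omega(\lambda)\ll T^{-Kn}$.
\item[(ii)] $\omega(\lambda)\ll Z^{-\kappa_0n}$.
\item[(iii)] $\alpha_n\le-n'+12K$, and $\alpha_j\le\alpha_n+n/10$ for all $j\ge n'+5K$.
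\end{enumerate}
\end{lem}
\begin{proof}
We have $\omega(\lambda)\asymp(C_0T)^{-\mathcal E}$, where
\[\mathcal E=\sum_{i<j}(\alpha_i-\alpha_j)-2\sum_{i\le j}\max(\alpha_i+\alpha_j-1,0).\]
Put $\beta=-\alpha_n\ge0$ and $s_j=\alpha_j+\alpha_{n-j}$. If $s_j>1$, then $A$ and $B$ vanish in a $j\times(n-j)$ corner block, and $f_{A,B}$ is reducible. So all $s_j\le1$. Hence $\alpha_j\le1/2$ for $j>n'$, and $\alpha_1\le1+\beta$. Also $\beta=\sum_{n'<j<n}s_j\le n'$.

The term $\max(\alpha_i+\alpha_{i'}-1,0)$ vanishes unless $i+i'<n$. In that case, with $j=n-i'$, it equals $\alpha_i-\alpha_j-\min(\alpha_i-\alpha_j,1-s_j)$. Sum over ordered pairs $(i,i')$, and bound the second copy of each diagonal term by $\alpha_i-\alpha_{n-i}$. This gives
\[\mathcal E\ge2\sum_{j>n'}(\alpha_j+\beta)+\sum_{i<j<n}\min(\alpha_i-\alpha_j,1-s_j).\]
Both arguments of each minimum lie in $[0,1+2\beta]$. Therefore
\begin{equation}\label{deficit}
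\mathcal E\ge2\sum_{j>n'}(\alpha_j+\beta),\qquad
\mathcal E\ge\frac1{1+2\beta}\sum_{n'<j<n}(1-s_j)\sum_{i\le n'}(\alpha_i-\alpha_j).
\end{equation}
If $\mathcal E\ge Kn$ then (i) holds, so suppose $\mathcal E<Kn$.

Suppose first that $\beta\ge2K+2$. The first inequality in \eqref{deficit} gives the second half of (iii), and also $\sum_{i\le n'}\alpha_i\ge n'(\beta-K)$. The second inequality then gives $\mathcal E\ge(n'-\beta)n'/4$. So $n'-\beta\le12K$, and (iii) holds.

Suppose now that $\beta<2K+2$. Put $\alpha_*=\alpha_{n'+1}$ and $U=\sum_{i\le n'}(\alpha_i-\alpha_*)$. The inner sum in \eqref{deficit} is $U+n'(\alpha_*-\alpha_j)$, and both terms are non-negative. We have $\alpha_*-\alpha_j\ge2\alpha_*-s_j$ and $\sum_{n'<j<n}(1-s_j)s_j\le\beta$. Hence both $U$ and $2(n'-\beta)\alpha_*-\beta$ are at most $O_k(\mathcal E/n)$, and
\[\sum_i|\alpha_i|\le2U+2n\max(\alpha_*,0)\ll_k\mathcal E/n+\beta .\]
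The first inequality in \eqref{deficit} gives $n\beta\le\mathcal E+2\sum|\alpha_i|$. For large $n$ it follows that $\sum|\alpha_i|\ll_k\mathcal E/n$, which is (ii).
\end{proof}

We call $g$ \emph{deep} if (iii) holds.

\begin{prop}\label{deep}
For all $f$ outside a subfamily of weight $o(|\Fam(T)|)$, at most $2^k$ of the orbits of Proposition~\ref{orbits} meet the support of $\Psi_g$ for some deep $g$.
\end{prop}
\begin{proof}
Let $(A,B)$ lie in such an orbit and in such a support. The $(i,j)$ entry of $\adj(xA-yB)$ is an integral form of degree $n-1$ with coefficients $\ll T^{n-1+\alpha_i+\alpha_j}$. Consider the block $i,j\ge n'+5K$. Its $2\times2$ minors have coefficients $\ll T^{48K+2n/5}$, and they are divisible by $f$. A nonzero integral multiple of $f$ has height $\gg T^n$, so these minors vanish.

The block therefore equals $(hu_iu_j)$ for some forms $h$ and $u_i$. By Proposition~\ref{orbits} the $u_i$ are linearly independent, so their common degree exceeds $n'-5K$. Thus $h$ has even degree less than $10K$. We may take $u_n$ primitive and $h$ integral. Since $h$ divides the $(n,n)$ entry, it has height $\ll T^{24K}$. There are $\ll T^{240K^2}$ such $h$, and $\delta(A,B)=h(\theta)$.

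Suppose that $h$ is a constant times a square times a divisor of $\Pi$. That divisor has even degree, which leaves $2^k$ choices. The norm condition on $\delta$ determines the constant modulo squares. So this case accounts for at most $2^k$ orbits.

Otherwise, let $h_1$ be the product of the irreducible factors of odd multiplicity in $h$ that do not divide $\Pi$. The norm condition forces $\Res(f,h_1)$ into a square class that depends only on $h$. For all but $O(\log T)$ primes $p$, as $f$ runs over its residue class modulo $\Pi$, its restriction to the reduced scheme $h_1=0$ over $\F_p$ is uniformly distributed. So at least a third of the possible reductions of $f$ modulo $p$ are excluded. By the large sieve \cite[\S12.1]{Se}, the surviving $f$ have proportion $\ll T^{-n/2}\log T$. Summing over $h$ gives $o(1)$.
\end{proof}

\section{Degree lowering}\label{deg}

\subsection{Conventions}
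Fix $\lambda$, let $F$ be one of the $F_i$, and let $c=c_i$. Put $P=T^{1/2}$ and $\lambda_i^+=\max(1,\lambda_i)$. Choose primes $p_{ij}\asymp T\lambda_i^+\lambda_j^+$, with a large implied lower constant, and set $\G=\bigoplus_{i\le j}\Z/p_{ij}\Z$. The support of $F$ injects into this quotient of $V$, and we regard $F$ as a function on $\G$. We have $T^N\le|\G|\ll Z^{n+1}T^N$.

For $\xi\in(\R/\Z)^N$ write $\xi\cdot M=\sum_{i\le j}\xi_{ij}M_{ij}$. Let $\tilde\xi$ be the symmetric matrix with $\xi\cdot(uv^t+vu^t)=u^t\tilde\xi v$. For characters $\xi$ of $\G$ put $\widehat G(\xi)=\E_{M\in\G}G(M)e(-\xi\cdot M)$. We write $\|x\|$ for the sup distance from $x$ to the integer lattice.

Let $\kappa>0$ be a small constant depending only on $k$, to be fixed in Section~\ref{cusp}, and take $n$ large in terms of $k$ and $\kappa$. A number $\eps$ is \emph{admissible} if $T^{-n/\kappa}\le\eps\le Z^{-n}$ and $\eps$ is at most a fixed negative power of $T$. That power may depend on $n$. Given an admissible $\eps$, we write
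\[X\lesssim Y\quad\text{if}\quad X\le\eps^{-C}Y\ \text{ for some $C$ depending only on $k$, and not on $\kappa$ or $n$.}\]
Thus $Z^n$, $T^{o(1)}$ and all constants depending on $n$ are $\lesssim1$.

An index $i$ is \emph{middle} if $n/4<i<3n/4$. In that case $\lambda_i^{\pm1}\le Z^{4/n}$. Fix disjoint sets $I_0,\dots,I_k$ of middle indices, each of size $\lfloor n/(3k+3)\rfloor$.

\begin{defn}
A \emph{piece} of $F$ is $F$ times the indicator function of a condition on the lattice $M\Z^n+\ell^v\Z^n$, where $\ell^v\le T^{n/4}$. We write $\|G\|_*\le X$ if $|G|\le X$ everywhere and $G$ is a linear combination of translates of pieces of $F$, with coefficients of total absolute value at most $X$.
\end{defn}

For the Gowers norms $\|\cdot\|_{U^s}$ on $\G$ see \cite[Ch.~11]{TV}. We write $\Delta_h$ for the iterated multiplicative derivative and $\mathcal C$ for complex conjugation. We use the \emph{box inequality}: if $|b_i|\le1$ and $b_i$ does not depend on $u_i$, then
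\[\Big|\E_{u_1,\dots,u_s}\Theta(u)\prod_{i=1}^sb_i(u)\Big|^{2^s}\le\E_{u^0,u^1}\prod_{\omega\in\{0,1\}^s}\mathcal C^{|\omega|}\Theta(u^\omega),\qquad u^\omega=(u_1^{\omega_1},\dots,u_s^{\omega_s}).\]
The aim of this section is the following theorem.

\begin{thm}[Degree lowering]\label{lowering}
There is a constant $C_1\ge1$, depending only on $k$, with the following property. If $\eps$ is admissible, $\|G\|_*\le1/\eps$ and $\|G\|_{U^{k+1}}\ge\eps$, then $|\widehat G(\xi)|\ge\eps^{C_1}$ for some $\xi$.
\end{thm}

\subsection{The bilinear structure}

\begin{lem}\label{bilinear}
Let $F'$ be a piece, and let $D$ be a function on $\G$ with $|D|\le1$ and $|\E F'D|\gtrsim1$. Let $L\ge1$ be a constant depending on $k$. Let $T_1$ be the least power of $\ell^2$ above $\eps^{-L/n^2}$, and put $P_1=(T/T_1)^{1/2}$.

Then there are a set $\mathcal G$ of integral $n\times n$ matrices, a box $\Bx\subset V$ centred at $0$, a function $\beta$ on $\Bx$ with $|\beta|\le1$, a number $Y\ge1$ with $Y^n\lesssim1$, and a real frequency $\xi_0$ with
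\begin{equation}\label{xi0}
|\xi_{0,ij}|\le\eps^{-1/n^2}/(T\lambda_i\lambda_j),
\end{equation}
such that the following hold. The exponents implied by $\lesssim$ do not depend on $L$.
\begin{enumerate}
\item[(a)] $\E_{g\in\mathcal G}\big|\E_{w\in\Bx}\,\beta(w)e(\xi_0\cdot g[w])D(g[w])\big|\gtrsim1$.
\item[(b)] For middle $i,j$, the $(i,j)$ side of $\Bx$ is $\gg T_1Y^{-8/n}$ and $\ll T_1Y^{8/n}$.
\item[(c)] The joint law of the middle columns of $g\in\mathcal G$ is pointwise $\lesssim$ that of independent uniform vectors in a box $\Omega\subset\Z^n$, centred at $0$, with sides $\asymp P_1Y^{4/n}\lambda_i^+$.
\item[(d)] We have $|\mathcal G|\gtrsim P_1^{n(n-1)}$. The lattices $g\Z^n$ are distinct, have cyclic quotient of order $P_1^n$, and $g\Z^n+\ell^v\Z^n$ satisfies the condition defining $F'$.
\end{enumerate}
\end{lem}
\begin{proof}
Since $n$ is large, $T_1^n\le1/\eps$ and $T_1\le T^{1/2}$. For $M\in\mathcal X_c$ the group $\Z^n/M\Z^n$ is cyclic. So a unique lattice of index $P_1^n$ in $\Z^n$ contains $M\Z^n$, and it determines $M\Z^n+\ell^v\Z^n$. For each lattice with cyclic quotient of this order, fix a basis that is Minkowski reduced for the norm $|(u_i/\lambda_i)_i|$, and let $g$ have these columns. Diagonalising $M$ over $\Z_\ell$ shows that $M=g[w]$ with $w\in V$. Conversely, $g[w]\in\mathcal X_c$ if and only if $\det w=c/P_1^{2n}$ and a condition on $(g,w)$ modulo $\ell$ holds. In that case $g[w]$ gives back the lattice $g\Z^n$.

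Let $e_j$ be the index of the span of the first $j$ columns of $g$ in its saturation; it is a power of $\ell$. Sort the $g$ into $T^{o(1)}$ classes according to $g$ modulo $\ell$, the $e_j$, and the dyadic sizes $P_1\rho_1\le\dots\le P_1\rho_n$ of the columns. Here $\prod\rho_j\asymp1$. Put $Y=\prod\max(\rho_j,\rho_j^{-1})$. We bound the mass of one class $\mathcal G$.

The saturations form a flag of primitive sublattices of $\Z^n$ with Euclidean covolumes $\ll H_j=ZP_1^j\rho_1\cdots\rho_j/e_j$. There are $\ll T^{o(1)}\prod_{j<n}H_j^2$ such flags, because the sum over all flags of $\prod_j\mathrm{covol}_j^{-s}$ converges for $s>2$. (This is the convergence of the Borel Eisenstein series \cite[II.1.5]{MW}.) By Hermite normal form, each flag comes from at most $\prod_{j<n}e_j$ lattices. Hence
\[|\mathcal G|\ll T^{o(1)}Z^{2n}P_1^{n(n-1)}e_{n-1}^{-1}\prod_{a<b}\rho_a/\rho_b .\]

If $F(g[w])\ne0$, then $w$ lies in a box $\Bx$ of the form $|w_{ij}|\ll T_1/(\rho_i\rho_j)$. As $w$ is nonsingular, $\rho_i\rho_{n+1-i}\ll T_1$ for all $i$. We have $|\Bx|\ll T_1^N\prod_{i\le j}\max(1,\rho_i\rho_j/T_1)$. The factors with $i+j\le n+1$ are bounded. Each other factor is $\ll$ the geometric mean of $\rho_j/\rho_{n+1-i}$ and $\rho_i/\rho_{n+1-j}$. Therefore
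\[T^{n-N}|\mathcal G||\Bx|\ll T^{o(1)}Z^{2n}T_1^n\,e_{n-1}^{-1}\prod_{\substack{a<b\\a+b\ne n+1}}(\rho_a/\rho_b)^{1/2}\lesssim e_{n-1}^{-1}Y^{-n/5}.\]
The last step uses $\sum_{a<b}|x_a-x_b|\ge\frac n2\sum|x_a|$, valid when $\sum x_a=0$.

Keep only the $g$ allowed by $F'$. Some class $\mathcal G$ contributes $\gtrsim1$ to $\E F'D$. For this class $e_{n-1}\lesssim1$, $Y^n\lesssim1$ and $|\Bx|\lesssim T_1^N$. Statements (b) and (d) follow. To obtain (a), expand $W$ as a Fourier integral; by rapid decay, frequencies violating \eqref{xi0} contribute negligibly.

Finally, the first $n-1$ columns determine $g$ up to $e_{n-1}$ choices, and column $j$ has $\ll Z(P_1\max(1,\rho_j))^n$ possible values. Together with (d), this gives (c).
\end{proof}

\subsection{Exponential sums}
Let $b(\xi)$ be the proportion of $u\in\Z^n\cap[-P,P]^n$ with $\|\tilde\xi u\|\le1/P$.

\begin{lem}\label{bohr}
\begin{enumerate}
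\item[(a)] $\sum_{\xi\in\widehat\G}b(\xi)^{3n}\lesssim1$.
\item[(b)] If $b(\xi)\ge1/H$, then all the points $\tilde\xi u$ with $u\in\Z^n\cap[-P,P]^n$ lie within $2/P$ of a set of $O(H)$ points.
\item[(c)] If moreover $H$ is at most a small enough power of $T$, then $\xi=a/q+O(H^C/T)$ with $a\in\Z^N$, $q\ll H$ and $C$ absolute.
\end{enumerate}
\end{lem}
\begin{proof}
(a) Let $J=3n$. A positive definite integral $m\times m$ matrix $x$, with $m\le n$, has $\ll(\det x)^{(J-m-1)/2}$ representations by the sum of $J$ squares. This follows from Siegel's formula and the boundedness of the product of local densities for $J\ge2m+3$; see \cite[\S\S5.6, 6.8]{Ki}. Applying it modulo the radical, any $x\in V$ with entries $O(T)$ equals $XX^t$ for $\ll T^{nJ/2-N}$ integral $n\times J$ matrices $X$.

We have $b(\xi)\ll\E\,e(u^t\tilde\xi v)$, where $u$ is uniform in $[-P,P]^n$ and $v$ is the difference of two uniform vectors in $[0,P/10n]^n$. So the sum in (a) is $\ll|\G|$ times the probability that $\sum_{j\le J}(u_jv_j^t+v_ju_j^t)$ vanishes in $\G$. That event allows $O(1)$ values in $V$. Since $2(uv^t+vu^t)=(u+v)(u+v)^t-(u-v)(u-v)^t$, each value has probability $\ll T^{-N}$.

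(b) Take a maximal set of $u$ whose images are more than $2/P$ apart. The translates by these $u$ of the set counted by $b(\xi)$ are disjoint and lie in $[-2P,2P]^n$.

(c) By (b), each entry $\alpha$ of $\tilde\xi$ satisfies $\|j\alpha\|\le4/P$ for $\gg P/H$ integers $|j|\le P$. By Vinogradov's lemma \cite[Lemma 3.2]{GT2}, $\alpha$ is within $O(H^C/T)$ of a rational with denominator $O(H^C)$. The columns of the resulting rational matrix generate a finite subgroup of $(\R/\Z)^n$, whose points are $\gg H^{-CN}$ apart. By (b) this subgroup has order $O(H)$, which bounds the common denominator.
\end{proof}

In the setting of Lemma~\ref{bilinear}, let $\Bx_i$ be the part of $\Bx$ supported on $I_i\times I_i$. For $v\in4\Bx_i$, let $\mu_v$ be the law of $g[v]$ when the columns of $g$ are independent and uniform in $\Omega$.

\begin{lem}\label{weyl}
If $v$ has rank $\varrho$, then $|\widehat\mu_v(\xi)|^2\lesssim b(\xi)^\varrho$. Here the implied exponent may depend on $L$.
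\end{lem}
\begin{proof}
Let $J$ index a nonsingular principal $\varrho\times\varrho$ submatrix of $v$. One step of Weyl differencing gives
\[|\widehat\mu_v(\xi)|^2\ll\E_{g'}\prod_{j\in J}\prod_{i=1}^n\min\Big(1,\frac1{P_1\|(\tilde\xi g'v)_{ij}\|}\Big),\]
where the columns of $g'$ lie in $2\Omega$. Fix the columns of $g'$ outside $J$. The others are then determined by the columns of $g'v$ in $J$. Each of the latter lies in a fixed union of $\ll T_1^nY^{12}Z$ cubes of side $P$. In one such cube, $\ll P^nb(\xi)$ vectors $u$ have $\tilde\xi u$ in a given cube of side $1/P$. Summing over the small cubes, each $j\in J$ contributes a factor $\ll T^{o(1)}T_1^{2n}Y^{12}Z\,b(\xi)$. The lemma follows because $T_1^{n^2}\ll\eps^{-L}$.
\end{proof}

\begin{lem}\label{fourier}
If $F'$ is a piece and $|\widehat{F'}(\xi)|\ge\eps^2$, then $b(\xi-\xi_0)\ge\eps^{C_2/n}$ for some $\xi_0$ satisfying \eqref{xi0}. The constant $C_2\ge1$ depends only on $k$.
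\end{lem}
\begin{proof}
Apply Lemma~\ref{bilinear} with $D(M)=e(-\xi\cdot M)$. In (a), move the average over the entries of $w$ outside $I_0\times I_0$ out of the absolute value, and square. The resulting expression is non-negative and depends only on the columns of $g$ in $I_0$. By (c) we may take those columns uniform in $\Omega$. Expanding the square gives
\[\E_v|\widehat\mu_v(\xi-\xi_0)|\gtrsim1,\]
where $v$ is the difference of two uniform elements of $\Bx_0$. The exponent so far is independent of $L$.

A symmetric matrix of rank $\varrho$ has a nonsingular principal $\varrho\times\varrho$ submatrix, and the complementary block is determined by the other entries. So by (b) the probability that $v$ has rank less than $|I_0|/2$ is
\begin{equation}\label{lowrank}
\ll(T_1Y^{-8/n})^{-|I_0|^2/8}.
\end{equation}
Choosing $L$ large in terms of $k$ makes this smaller than any prescribed power of $\eps$. Hence some $v$ of rank at least $|I_0|/2$ has $|\widehat\mu_v(\xi-\xi_0)|\gtrsim1$. Now apply Lemma~\ref{weyl}.
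\end{proof}

\subsection{Proof of Theorem \ref{lowering}}
Rescale so that $\|G\|_*\le1$. We show that, for $1\le s\le k-1$,
\[\|G\|_{U^{s+2}}\gtrsim1\quad\Longrightarrow\quad\|G\|_{U^{s+1}}\gtrsim1 .\]
This suffices, since $\|G\|_{U^2}^2\le\sup|\widehat G|$.

\medskip\noindent\emph{Step 1: a function that correlates with a piece.}
We have $\E_{h\in\G^s}\|\Delta_hG\|_{U^2}^4\gtrsim1$. So there are a set $\mathcal H\subset\G^s$ of density $\gtrsim1$ and characters $\xi(h)$ with $|\widehat{\Delta_hG}(\xi(h))|\gtrsim1$ for $h\in\mathcal H$. For suitable numbers $\gamma(h)$ with $|\gamma|=1_{\mathcal H}$, the function
\[D(x)=\E_h\,\gamma(h)e(-\xi(h)\cdot x)\prod_{\omega\ne0}\mathcal C^{|\omega|}G(x+\omega\cdot h)\]
satisfies $|\E GD|\gtrsim1$. Hence $D$ correlates with a translate of a piece. After translating $G$, we may assume $|\E F'D|\gtrsim1$ for a piece $F'$. Apply Lemma~\ref{bilinear}, and extend $\beta$ by zero.

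\medskip\noindent\emph{Step 2: eliminating $G$.}
In Lemma~\ref{bilinear}(a), insert the definition of $D$ and replace each $h_i$ by $h_i+g[u_i]$, with $u_i$ uniform in $\Bx_i$. Substitute $w=w_0-u_1-\dots-u_s$, so that $w_0\in2\Bx$. A factor $G$ with $\omega_i=1$ is now independent of $u_i$. The box inequality removes all these factors and gives
\[\E_{u^0,u^1}\E_{g,h}\prod_\omega1_{\mathcal H}(h+g[u^\omega])\;\Big|\E_{w_0}\beta_u(w_0)\,e(-\zeta\cdot g[w_0])\Big|\gtrsim1,\qquad\zeta=\sum_\omega(-1)^{|\omega|}\xi(h+g[u^\omega]).\]
Here $\beta_u$ is a product of translates of $\beta$ and $\bar\beta$, independent of $g$ and $h$. The frequency $\xi_0$ has cancelled.

We continue as in Lemma~\ref{fourier}. Move the entries of $w_0$ outside $I_0\times I_0$ out of the absolute value, and square. The expression is non-negative and involves only middle columns of $g$, so we may take them independent and uniform in $\Omega$. Expand the square, and let $v_0$ be the difference of the two copies of the $I_0\times I_0$ block. Put $v_i=u_i^1-u_i^0$ for $i\ge1$. We obtain
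\[\E_{v_0,\dots,v_s}\big|[\mu_{v_0},\dots,\mu_{v_s}]\big|\gtrsim1,\]
where for probability measures $\mu_i$ on $\G$ we define $[\mu_0,\dots,\mu_s]=\E_{y_i\sim\mu_i}\Xi(y_0,\dots,y_s)$ and
\[\Xi(y_0,\dots,y_s)=\E_h\prod_{\omega\in\{0,1\}^s}1_{\mathcal H}(h+\omega y)\;e\Big(\sum_\omega(-1)^{|\omega|}\xi(h+\omega y)\cdot y_0\Big),\qquad h+\omega y=(h_i+\omega_iy_i)_i .\]
The $y_i=g[v_i]$ are independent because the sets $I_i$ are disjoint. The exponent is still independent of $L$. By \eqref{lowrank}, for $L$ large we can fix $v_0,\dots,v_s$, each of rank at least $|I_0|/2$, such that the measures $\mu_i=\mu_{v_i}$ satisfy $|[\mu_0,\dots,\mu_s]|\gtrsim1$.

\medskip\noindent\emph{Step 3: passing to uniform directions.}
The function $\Xi$ is the mean of the multiplicative derivative of $(h_0,h)\mapsto1_{\mathcal H}(h)e(\pm\xi(h)\cdot h_0)$, taken once in each of the $s+1$ variables. So it is positive definite in each $y_i$ separately, and bounded by $1$. With the other measures fixed, we can therefore write
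\[[\mu_0,\dots,\mu_s]=\sum_{\zeta\in\widehat\G}\widehat\mu_i(\zeta)\sigma(\zeta),\qquad\sigma\ge0,\quad\sum\sigma\le1 .\]
By Lemmas~\ref{bohr}(a) and \ref{weyl}, there is an integer $m=O_k(1)$ with $\sum_\zeta|\widehat\mu_i(\zeta)|^{2m}\lesssim1$. Let $\mu_i'$ be the probability measure with Fourier transform $|\widehat\mu_i|^{2m}$. Its density is $\lesssim1$. H\"older's inequality, applied in each slot in turn, gives $[\mu_0',\dots,\mu_s']\gtrsim1$.

For fixed $y_i$, the average of $\Xi$ over the other variables is non-negative. Indeed, as $s\ge1$, there is another slot, and its measure has non-negative Fourier transform. So we may replace $\mu_i'$ by the uniform measure at a cost $\lesssim1$. The uniform measure also has non-negative Fourier transform, so we can do this in every slot. We conclude that for a proportion $\gtrsim1$ of pairs $h^0,h^1\in\G^s$,
\[\text{all }h^\omega\in\mathcal H\quad\text{and}\quad\sum_\omega(-1)^{|\omega|}\xi(h^\omega)=0 .\]

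\medskip\noindent\emph{Step 4: lowering the degree.}
Fix a popular $h^1$. For a set of $h\in\mathcal H$ of density $\gtrsim1$ we then have $\xi(h)=\sum_i\xi_i(h)$, where $\xi_i$ does not depend on $h_i$. So
\[\E_{x,x',h}\,\Delta_hG(x)\overline{\Delta_hG(x')}\prod_ie(\xi_i(h)\cdot(x'-x))\gtrsim1 .\]
For fixed $x,x'$, every factor other than $G(x+\sum h_i)\overline{G(x'+\sum h_i)}$, or its conjugate, omits some $h_i$. By the box inequality and H\"older's inequality, the left side is at most $\E_{y}\|\Delta_yG\|_{U^s}\le\|G\|_{U^{s+1}}^2$. \qed

\section{Bounded models and cutting off the cusp}\label{cusp}

\subsection{Restriction to a hyperplane}
A matrix in the support of $F$ is almost determined by its restriction to a hyperplane.

\begin{lem}\label{hyperplane}
Let $u\in\Z^n$ be supported on the middle indices, let $\ell^v\le T^{n/4}$, and let $M_0\in V$. The number of $M=M_0+ux^t+xu^t$, with $x\in\Z^n$, such that $F(M)\ne0$ and $u\notin M\Z^n+\ell^v\Z^n$ is $\ll T^{o(1)}\ell^{2v}Z^5$.
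\end{lem}
\begin{proof}
We may assume $u$ is primitive. All these $M$ have the same restriction $M'$ to $u^\perp\cap\Z^n$. Its determinant is $\Delta=u^t\adj(M)u$. Let $\pi\colon\Z^n\to\Z/c\Z$ have kernel $M\Z^n$. Diagonalising over $\Z_\ell$ shows that $\Delta$ is congruent modulo $c$ to a unit times $\pi(u)^2$. So $\Delta\ne0$ and $v_\ell(\Delta)<2v$.

Extend a basis of $u^\perp\cap\Z^n$ to one of $\Z^n$, and write $M=\left(\begin{smallmatrix}M'&y\\y^t&*\end{smallmatrix}\right)$. The corner entry is determined by $y$, and $y^tM'^{-1}y\equiv-c/\Delta\pmod1$. Let $\Delta'$ be the part of $\Delta$ prime to $\ell$. The congruence shows that $y$ generates the part of order $|\Delta'|$ of the cokernel of $M'$, and determines its component there up to a square root of $1$ modulo $\Delta'$. So $y$ lies in $\ll T^{o(1)}\ell^{2v}$ classes of the cokernel.

If $M$ and $\widetilde M$ give the same class, then $\widetilde M=(1+ua^t)M(1+au^t)$ for some integral $a\perp u$. A direct computation gives
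\[\widetilde M-M=ux^t+xu^t,\qquad x=\tfrac12(M+\widetilde M)a .\]
On the support of $F$, the matrix $M^\circ/T$ and its inverse are bounded. Divide this support into $O(1)$ cells, so small that $(M^\circ+\widetilde M^\circ)/2T$ has bounded inverse for $M,\widetilde M$ in one cell. Within a cell we have $|(u_i/\lambda_i)_i|\cdot|(x_i/\lambda_i)_i|\ll T$, and hence $|\lambda_ia_i|\ll Z^{4/n}$ for all $i$. This leaves $\ll Z^5$ choices of $a$.
\end{proof}

\subsection{The models}

\begin{thm}[Bounded models]\label{model}
For each admissible $\eps$ there is a function $F^\eps$ on $\G$ with $\|F^\eps\|_*\le\eps^{-\kappa}$ and $\sup|\widehat F-\widehat{F^\eps}|\le\eps$.
\end{thm}
\begin{proof}
Put $m=\lceil200C_2/\kappa\rceil$ and $R=\lceil\eps^{-3C_2/(mn)}\rceil$. Let $\ell^v$ be the largest power of $\ell$ not exceeding $\eps^{-\kappa/10}$. For large $n$,
\[R^{10n}\ll\eps^{-\kappa/6},\qquad R^{4m^2}\le\eps^{-\kappa/20},\qquad\eps^{-5/n^2}\le R\ll T^{1/60},\qquad\ell^v\le T^{n/4}.\]

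\smallskip\noindent\emph{Dividing $F$ into pieces.}
Choose $\lfloor n/3m\rfloor$ disjoint blocks of $m$ middle indices. Call a block \emph{good} for $M$ if $M\Z^n+\ell^v\Z^n$ contains no nonzero vector that is supported on the block and has entries at most $R^3$. A lattice with cyclic quotient of order $P_1^n$ is the kernel of a primitive linear form modulo $P_1^n$, and the coefficients of that form on different blocks vary independently. Each block is bad for a proportion at most $(3R^3)^mR^3\ell^{-v}\ll\eps^{\kappa/20}$ of all linear forms. So $\ll\eps^{\kappa n/80m}P_1^{n(n-1)}$ lattices have no good block. By Lemma~\ref{bilinear}(d) with $D=1$, the piece of $F$ with no good block has mean less than $\eps^2$ when $n$ is large. We discard it, and divide the rest of $F$ into pieces according to the first good block.

Let $F'$ be one of these pieces, and let $\mathbf e_1,\dots,\mathbf e_m$ be the standard basis vectors of its block. Let $\mathfrak X$ be the box of $x\in\Z^n$ with $|x_i|\le T\min(1,\lambda_i)/R^{10}$. For $x^{(1)},\dots,x^{(m)}\in\mathfrak X$ and an integral $m\times m$ matrix $E$, put
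\[y(E,x)=\sum_{i,j}E_{ij}\big(\mathbf e_ix^{(j)t}+x^{(j)}\mathbf e_i^t\big).\]
Let $w$ be a smooth function supported in $[-1,1]$ with $|w|\le w(0)=1$. Define
\[\gamma(E)=e(\operatorname{tr}E/R)\prod_{i,j}w(E_{ij}/R^3),\qquad F''(M)=-\sum_{E\ne0}\gamma(E)\,\E_xF'(M-y(E,x)).\]
We take $F^\eps$ to be the sum of the $F''$. Its coefficients have total absolute value at most $nR^{4m^2}$.

\smallskip\noindent\emph{The pointwise bound.}
For $E\ne0$, choose $j$ with $u=\sum_iE_{ij}\mathbf e_i\ne0$, and average over $x^{(j)}$ alone. The matrices $y(E,x)$ have entries $o(T)$, so reduction to $\G$ creates no new coincidences. Since $|\mathfrak X|\gg T^n/(ZR^{10n})$, Lemma~\ref{hyperplane} gives
\[\E_xF'(M-y(E,x))\ll T^{o(1)}\ell^{2v}Z^6R^{10n}\le\eps^{-\kappa/2}.\]
Hence $\|F^\eps\|_*\le\eps^{-\kappa}$.

\smallskip\noindent\emph{The Fourier bound.}
With $\Theta_{ij}=\mathbf e_i^t\tilde\xi x^{(j)}$ we have
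\[\widehat{F'}(\xi)-\widehat{F''}(\xi)=\widehat{F'}(\xi)\;\E_x\sum_E\gamma(E)\,e\Big(-\sum_{i,j}E_{ij}\Theta_{ij}\Big).\]
If $|\widehat{F'}(\xi)|<\eps^2$, this is at most $\eps^2R^{4m^2}$ in absolute value. Otherwise, Lemma~\ref{fourier} gives $\xi'=\xi-\xi_0$ with $b(\xi')\ge\eps^{C_2/n}$.

Each of the $R^m$ vectors $\sum_jb_jx^{(j)}$ with $0\le b_j<R$ can be written as $u+\lfloor P/R^2\rfloor u'$ with $u,u'\in[-P,P]^n$. By Lemma~\ref{bohr}(b), their images under $\tilde\xi'$ lie within $4/R^2$ of $O(\eps^{-2C_2/n})$ points. This is fewer than $R^m$ points. So there is a nonzero $a\in\Z^m$, with entries less than $R$ in absolute value, such that $\|\tilde\xi'\sum_ja_jx^{(j)}\|\le8/R^2$. By \eqref{xi0}, the middle coordinates of $\tilde\xi_0\sum_ja_jx^{(j)}$ are at most $1/R^2$. Thus $\|\Theta a\|\le9/R^2$.

On the other hand $\|a/R\|\ge1/R$. So some entry of $\Theta-R^{-1}\mathrm{Id}$ is at distance at least $1/(2mR^2)$ from $\Z$. By Poisson summation, the sum over the corresponding entry of $E$ is smaller than any fixed negative power of $R$, and hence of $T$. Summing over the pieces proves the theorem.
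\end{proof}

For $\eps<T^{-n/\kappa}$ we set $F^\eps=F$, which has the same two properties.

\subsection{Transference}
The function $\Psi_g$ is a smooth cutoff to a box inside $\G^2$, multiplied by fixed congruence conditions. So its Fourier coefficients have total absolute value $O(1)$. Any character of $(A,B)$ is a product of characters of $a_0A-B$ and $a_1A-B$, and multiplying by a character preserves the $U^{k+1}$ norm. The generalised von Neumann inequality \cite[Ch.~11]{TV} therefore gives, for each $j$,
\begin{equation}\label{vN}
|\Lambda_g(G_0,\dots,G_k)|\ll Z^{2n+2}\,\|G_j\|_{U^{k+1}}\prod_{i\ne j}\sup|G_i| .
\end{equation}
Put $C_3=24C_1$. We now fix $\kappa$ so small that $16(k+1)C_1\kappa<1$ and $2(k+1)C_3\kappa<\kappa_0$.

\begin{cor}\label{transfer}
Let $\eps\le Z^{-C_3n}$ be admissible. Suppose that $\|G_i\|_*\le\eps^{-\kappa}$, with respect to $F_i$, and that $\sup|\widehat F_i-\widehat G_i|\le\eps$ for each $i$. Then $\Lambda_g=\Lambda_g(G_0,\dots,G_k)+o(1)$.
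\end{cor}
\begin{proof}
Put $\eps_j=\eps^{2^j}$. Let $G_{i,0}=G_i$ and $G_{i,j}=F_i^{\eps_j}$ for $j\ge1$. After $O(1)$ steps $\eps_j$ ceases to be admissible, and then $G_{i,j}=F_i$. While $\eps_j$ is admissible, the difference $G=G_{i,j+1}-G_{i,j}$ has $\|G\|_*\le2\eps_j^{-2\kappa}$ and $\sup|\widehat G|\le2\eps_j$. Theorem~\ref{lowering}, with parameter $\eta=\eps_j^{1/2C_1}$, gives $\|G\|_{U^{k+1}}<\eta$. Changing one slot at a time and using \eqref{vN}, the passage from $j$ to $j+1$ costs $\ll Z^{2n+2}\eta\,\eps_j^{-2k\kappa}\le\eta^{1/2}$.
\end{proof}

\begin{prop}\label{cut}
For any fixed $\sigma>0$, the $g\in\mathcal F$ that are not deep and have $Z>T^\sigma$ contribute $o(1)$ to $\int\Lambda_g\,dg$.
\end{prop}
\begin{proof}
By Lemma~\ref{regions} there are $T^{o(1)}$ dyadic ranges to consider. In case (i), the trivial bound $\Lambda_g\ll T^{(k+1)n}\mathcal N(\lambda)$ shows that a range contributes $\ll T^{-n}$. In case (ii), take $\eps=Z^{-C_3n}$. Then $\Lambda_g\ll\eps^{-(k+1)\kappa}\mathcal N(\lambda)$. This follows from Corollary~\ref{transfer} with $G_i=F_i^\eps$ if $\eps$ is admissible, and from the trivial bound if not. So a range contributes $\ll Z^{-\kappa_0n/2}$.
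\end{proof}

\section{The product of local volumes}\label{body}

\subsection{Matrices of fixed determinant}
On the level sets of a submersion we use the Leray measure, the quotient of the standard measures on source and target. Fix $c=dT^n$, where $d$ is one of the $d_i$. Let $\nu_\infty$ be the Leray measure on the real symmetric matrices of determinant $d$. Let $\nu_p$ be the one on symmetric matrices over $\Z_p$ of determinant $c$, with rank $n-1$ modulo $p$ if $p=\ell$. Put $\nu=\prod_v\nu_v$. Let $\has_v=\pm1$ be the Hasse invariant. It equals $1$ on the support of $\nu_p$ for odd $p$, and on unimodular matrices $\has_2$ depends only on the reduction modulo $8$.

We need the following case of the theorem of Einsiedler--Margulis--Mohammadi--Venkatesh.

\begin{thm}[{\cite[Theorem 1.5]{EMMV}}]\label{emmv}
There are $\sigma_0>0$ and a Sobolev norm $\mathcal S$ on $\SL_n(\Q)\backslash\SL_n(\A)$ with the following property. Let $M_0$ be a nondegenerate rational quadratic form in $n$ variables, let $H$ be the image of $\Spin(M_0)(\A)$, and let $x\in\SL_n(\A)$. The invariant probability measure $\mu$ on $\mathcal Y=\SL_n(\Q)Hx$ satisfies
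\[\Big|\int\phi\,d\mu-\int\phi\Big|\ll\operatorname{vol}(\mathcal Y)^{-\sigma_0}\mathcal S(\phi)\]
for smooth compactly supported $\phi$. Here $\operatorname{vol}(\mathcal Y)^{-1}$ is the measure of the intersection of $x^{-1}Hx$ with a fixed bounded neighbourhood of $1$, for the Haar measure that induces $\mu$.
\end{thm}

For $\phi$ supported in a fixed compact set, $\mathcal S(\phi)$ is bounded polynomially in the level of $\phi$ and in finitely many of its derivatives.

\begin{lem}\label{equi}
Let $Y\ge2$. Let $\Phi_\infty$ be smooth and supported in $|x|\le Y$, with derivatives of order $j$ bounded by $O_j(Y^j)$. Let $\Phi_f$ be a function on $V/qV$, with $q\le Y$ and $|\Phi_f|\le1$. Then, for some $\sigma_1>0$ depending on $n$,
\[T^{n-N}\sum_{M\in\mathcal X_c}\Phi_\infty(M/T)\Phi_f(M)=\int\Phi_\infty\Phi_f\,(1+\has_\infty\has_2)\,d\nu+O(Y^{O(1)}T^{-\sigma_1}).\]
\end{lem}
\begin{proof}
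This is the standard unfolding argument \cite{DRS,EM,BR}. Let $\Phi$ be the corresponding function on the adelic points of $\{\det=c\}$. Its support meets finitely many $\SL_n(\A)$-orbits, distinguished by the signature and by $\has_2$. By Hasse--Minkowski, such an orbit has rational points exactly when $\has_\infty\has_2=1$, and they then form one orbit $\SL_n(\Q)M_0$.

Let $\phi\ge0$ be a bump function of integral $1$ at the identity coset, of level $q$ and real radius $\eta$. With Tamagawa measures, unfolding gives
\[\int\phi(g)\sum_{M\in\SL_n(\Q)M_0}\Phi(g^{-1}M)\,dg=\int_{\SO(M_0)(\A)\backslash\SL_n(\A)}\Phi(x^{-1}M_0)\int_{\SO(M_0)(\Q)\backslash\SO(M_0)(\A)}\phi(hx)\,dh\,dx .\]
The inner domain has volume $2$, and its measure is an average of translates of the measure in Theorem~\ref{emmv}.

We bound the volumes of these orbits from below. The form $M_0$ is rationally equivalent to $\diag(\pm1,\dots,\pm1)$, so only finitely many groups occur up to isomorphism. At $p\ne\ell$, the integral points of $x^{-1}Hx$ form the stabiliser of a unimodular lattice. At $\ell$ they stabilise a unimodular lattice and also a sublattice of it with cyclic quotient of order $\sqrt c$. The second condition cuts out a subgroup of index $\gg T$. The real place contributes a factor $Y^{O(1)}$. So $\operatorname{vol}(\mathcal Y)\gg T/Y^{O(1)}$, and the inner integral is $2+O((Y/\eta)^{O(1)}T^{-\sigma_0})$.

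After rescaling at infinity, the quotient measure $dx$ is $T^{N-n}\nu$. On the support of $\phi$, the function $\Phi$ changes by at most $\eta Y^{O(1)}$ times a majorant, to which the same formula applies. Taking $\eta$ to be a small negative power of $T$ finishes the proof.
\end{proof}

\subsection{The periodic model}
Take $\eps=T^{-\sigma_2}$ with $\sigma_2$ small in terms of $n$. Assume that $Z\le T^\sigma$, with $\sigma$ small in terms of $n$ and $\sigma_2$. By Lemmas~\ref{fourier} and \ref{bohr}(c), there is a $C_4\ge2$, depending only on $k$, such that with $Q=\eps^{-C_4/n}$,
\[|\widehat F(\xi)|\ge\eps^2\quad\Longrightarrow\quad\xi=a/q_0+O(Q/T)\ \text{ with }q_0\le Q.\]
Let $\phi$ be a smooth compactly supported function on $\R^N$ with integral $1$, whose moments of orders $1$ to $n$ vanish. Let $q_S$ be a fixed high power of the product of the primes in $S$. Put $U=T/Q^2$ and
\[u_q(y)=(q/U)^N\phi(y/U)1_{qV}(y),\qquad\gamma_q=\sum_{j\le Q/q}\mu(j),\qquad F^\flat=\sum_{q\le Q}\gamma_q\,F*u_{q_Sq},\]
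where $\mu$ is the M\"obius function and $F*u(M)=\sum_yF(M-y)u(y)$.

For $q_0\le Q$, the sum of $\gamma_q$ over the $q\le Q$ with $q_0\mid q_Sq$ equals $1$. By Poisson summation, $\widehat{F^\flat}(\xi)=\widehat F(\xi)(1+O(Q^{-n}))$ at the frequencies above. At the other frequencies $|\widehat{F^\flat}|\ll\eps^2Q^2$. Lemma~\ref{equi} gives $\E F\ll1$, so $\sup|\widehat F-\widehat{F^\flat}|\le\eps$.

The equation $\det M=c$ is smooth over $\Z_p$ on the support of $\nu_p$. For $p=2$ this uses that $n$ is odd, so that $\adj M$ has an odd diagonal entry. Hence, for $q_S\mid q$ and $q\le q_SQ$, Lemma~\ref{equi} gives
\begin{equation}\label{localmodel}
F*u_q(M)=(1+\has_\infty(M)\has_2(M))\,\rho_\infty(M/T)\prod_p\rho_{p,v_p(q)}(M)+O(T^{-\sigma_1/2}).
\end{equation}
Here
\[\rho_\infty(x)=Q^{2N}\int W(y^\circ)\phi(Q^2(x-y))\,d\nu_\infty(y),\]
$\rho_{p,0}$ is the total mass of $\nu_p$, and for $e\ge1$ the function $\rho_{p,e}$ is $p^e$ times the indicator of $\det M\equiv c\pmod{p^e}$, with the rank condition if $p=\ell$. It follows that $\|F^\flat\|_*\ll Q^5\le\eps^{-\kappa/2}$. So Corollary~\ref{transfer} applies, and
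\[\Lambda_g=\Lambda_g(F_0^\flat,\dots,F_k^\flat)+o(1).\]

\subsection{The singular series}
Write $M_i=a_iA-B$. For $p\notin S$ and $\mathbf e=(e_0,\dots,e_k)$, let $\sigma_p(\mathbf e)$ be the average of $\prod_i\rho_{p,e_i}(M_i)$ over pairs with entries in $\Z_p$, the $i$th factor being formed with $c_i$. Let $\tau_p(\mathbf e)$ be its backward difference in all $k+1$ variables, with $\sigma_p=0$ if some $e_i<0$.

\begin{lem}\label{series}
We have $\tau_p(0)=1+O(p^{-2})$ and $\sum_{\mathbf e\ne0}|\tau_p(\mathbf e)|\ll p^{-2}$, with constants independent of $S$ and $T$.
\end{lem}
\begin{proof}
A symmetric matrix over $\F_p$ is nonsingular with probability $\prod_{j\le n,\ j\text{ odd}}(1-p^{-j})$. As $n$ is odd, its determinant is then uniform in $\F_p^\times$. So $\rho_{p,0}=1+O(p^{-2})$.

Suppose that $\max e_i=1$, and say $e_0=1$. Fix a form $f$ over $\F_p$ with $f(a_0)\ne0$, and count the pairs with $f_{A,B}=f$ by means of the self-adjoint operator $C=M_0^{-1}A$. The pairs with cyclic $C$ of given characteristic polynomial fall into $\GL_n(\F_p)$-orbits indexed by $O^\times/O^{\times2}$, with stabilisers $O^\times[2]$, where $O=\F_p[C]$. So there are $|\GL_n(\F_p)|$ of them, and $|\SL_n(\F_p)|$ of them have the required $\det M_0$. If $C$ is not cyclic, the symmetric forms for which it is self-adjoint make up a space of smaller dimension than its centraliser. So such $C$ give $O(p^{n^2-2})$ pairs. They occur only if $\disc f=0$. This holds for a proportion $O(1/p)$ of the relevant affine space of forms, since that space contains an irreducible form. Hence $\sigma_p(\mathbf e)=1+O(p^{-2})$, and $\tau_p(\mathbf e)\ll p^{-2}$.

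Suppose now that $e=\max e_i\ge2$. Keep the congruences modulo $p$, and expand the higher ones in additive characters. Then $\tau_p(\mathbf e)$ is a combination, of total weight $\ll p^{(k+1)(e+1)}$, of averages of $e(\sum_i\alpha_i\det M_i/p^e)$ against conditions modulo $p$. Here some $\alpha_i$, say $\alpha_0$, is a unit, and $M_i$ is invertible whenever $\alpha_i\ne0$. Put $j=\lfloor e/2\rfloor$. Shifting $B$ by multiples of $p^{e-j}$ shows that only pairs with $\sum\alpha_i\adj M_i\equiv0\pmod{p^j}$ contribute. We have $M_i=M_0(1+(a_i-a_0)C)$, and the $a_i$ are distinct modulo $p$. So for these pairs a primitive polynomial of degree at most $k$ kills $C$ modulo $p^j$.

Fix $M_0$ and let $A$ be random. Start from a primitive vector $v_1$. Write $Cv_i\equiv p^{s_i}v_{i+1}$ modulo $\langle v_1,\dots,v_i\rangle$, with $v_1,\dots,v_{i+1}$ part of a basis. Given the earlier steps, $Av_i$ is uniform on a coset of a direct summand of rank $n-i+1$. So for $i\le k$ we have $s_i\ge s$ with probability at most $p^{-s(n-2k)}$. The polynomial relation makes the index of $\langle v_1,Cv_1,\dots,C^kv_1\rangle$ in its saturation divisible by $p^j$, and this forces some $s_i\ge j/k^2$. Thus $\tau_p(\mathbf e)\ll p^{(k+1)(e+1)-(n-2k)e/3k^2}$, which is enough for large $n$.
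\end{proof}

\subsection{The local masses}
We recall two facts from \cite[\S\S2, 6]{HSV}, which build on \cite{Wo}. Let $O$ be $\R$ or $\Z_p$, and let $f$ be a form over $O$ with unit discriminant and associated \'etale algebra $O_f$.
\begin{enumerate}
\item The $\SL_n(O)$-orbits over $f$ form a torsor under $(O_f^\times/O_f^{\times2})_{\Nm=1}$, acting by scaling the trace forms. Their stabilisers are $O_f^\times[2]_{\Nm=1}$.
\item There is a constant $\mathcal J\in\Q^\times$ such that, over these forms,
\[\int\Phi(v)\,dv=|\mathcal J|\int\sum_{\text{orbits }v\text{ over }f}\frac1{|\mathrm{Stab}(v)|}\int_{\SL_n(O)}\Phi(gv)\,dg\,df .\]
\end{enumerate}
The Haar measures are normalised so that $\mathrm{Vol}(\mathcal F)\prod_p\mathrm{Vol}(\SL_n(\Z_p))=1$. By the first fact, the mass $m_v=\sum1/|\mathrm{Stab}|$ is $2^{-r_2}$ at infinity, $2^{n-1}$ at $2$, and $1$ at odd primes. So $m_\infty m_2=2^r$.

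\begin{lem}[The $2$-adic sign]\label{sign}
If $f$ is irreducible modulo $2$, the mean of $\has_2(M_0)$ over the $\SL_n(\Z_2)$-orbits above $f$ has absolute value $2^{-n'}$.
\end{lem}
\begin{proof}
Let $L=O_f\otimes\Q_2$, the unramified extension of degree $n$. As $n$ is odd, $L^\times/L^{\times2}$ is the orthogonal sum, for the Hilbert symbol, of $\Q_2^\times/\Q_2^{\times2}$ and the kernel of the norm. This kernel consists of unit classes and is nondegenerate of dimension $2n'$. The forms $M_0$ are $q_\delta=\Tr(\gamma\delta x^2)$, with $\gamma$ fixed and $\delta$ in the kernel. In the Witt ring, $q_1-q_\delta-q_{\delta'}+q_{\delta\delta'}$ is the transfer of $\gamma\langle1,-\delta\rangle\langle1,-\delta'\rangle$. The transfer of the anisotropic quaternary form is nonzero \cite[\S2]{Mi}. So $\has_2(q_\delta)/\has_2(q_1)$ is a quadratic form in $\delta$ whose polar form is the Hilbert symbol. Its mean is a normalised Gauss sum.
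\end{proof}

\begin{prop}\label{mainbody}
If $\sigma$ is small enough, then
\[T^{n(n-k)}\int_{g\in\mathcal F,\ Z\le T^\sigma}\Lambda_g\,dg\le2^{k+r}\big(1+2^{-n'}+O(1/z)+o(1)\big)|\Fam(T)|,\]
where the constant in $O(1/z)$ does not depend on $z$.
\end{prop}
\begin{proof}
Insert \eqref{localmodel} into $\Lambda_g(F_0^\flat,\dots,F_k^\flat)$. On the support of $\Psi_g$, the $M_i$ are congruent modulo $8$. They also have the same signature, since $f_{A,B}$ has no root in $[a_0,a_k]$. Hence
\[\prod_i(1+\has_\infty(M_i)\has_2(M_i))=2^k(1+\has_\infty(M_0)\has_2(M_0)).\]
The moduli and the derivatives are bounded by small powers of $T$. So for each of the two terms on the right, the sum over $(A,B)$ is, up to $o(1)$, a real integral times an average over residue classes.

Consider the real integral. The function $\rho_\infty$ has the form $Q^2\rho(x,Q^2(\det x-d))$. Here the derivatives of $\rho$, and the size of its support, are $\ll Z^{O(1)}$, and $\int\rho(x,s)\,ds=W(x^\circ)+O(Z^{O(1)}Q^{-2})$ when $\det x=d$. The functions $\det M_i$ are part of a coordinate system near each point of the support of $\psi$. So the integral equals, up to $O(Z^{O(1)}Q^{-2})=o(1)$, the Leray integral of $\psi(g^{-1}\,\cdot)$ or of $\has_\infty\psi(g^{-1}\,\cdot)$ over $\{\det M_i=d_i\}$. This does not depend on $g$. For the first term it equals $|\mathcal J|m_\infty\mathcal V_\infty$, where $\mathcal V_\infty$ is the Leray integral of $\varphi$ over $\{f(a_i)=d_i\}$.

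At $p\in S$, the map $(A,B)\mapsto f_{A,B}$ pushes Haar measure forward to the constant density $|\mathcal J|_p\mathrm{Vol}(\SL_n(\Z_p))m_p$ on the forms satisfying the condition at $p$. With the sign $\has_2$ the density is locally constant. Since $q_S$ is highly divisible by $p$, the local factor is independent of the moduli. For the first term it is this constant times $\mathcal V_p$, the Leray volume of the forms over $\Z_p$ with $f(a_i)=c_i$ that satisfy the condition at $p$.

At the other primes, the weights $\gamma_q$ produce the sum of $\prod_{p\notin S}\tau_p(v_p(q_0),\dots,v_p(q_k))$ over $q_0,\dots,q_k\le Q$ prime to $S$. By Lemma~\ref{series} this is $1+O(1/z)$.

By Lemma~\ref{sign}, the second term is at most $2^{-n'}$ times the first in absolute value. Counting lattice points in an affine space gives $|\Fam(T)|\sim T^{n(n-k)}\mathcal V_\infty\prod_{p\in S}\mathcal V_p$. Now integrate over $g$. The product formula removes $\mathcal J$ once $S$ contains the primes at which it is not a unit, and $\mathrm{Vol}(\mathcal F)\prod_{p\in S}\mathrm{Vol}(\SL_n(\Z_p))=1+O(1/z)$.
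\end{proof}

\section{Statistical consequences}\label{stat}

\begin{proof}[Proof of Theorem \ref{main}]
The first assertion is Proposition~\ref{forced}. Remove the exceptional forms of Proposition~\ref{deep}. Above each remaining $f$, Proposition~\ref{orbits} supplies at least $2^r|\Cl(K_f)[2]|-2^k$ orbits that receive no contribution from deep $g$ in \eqref{unfold}. By Propositions~\ref{cut} and \ref{mainbody},
\[\operatorname{Avg}\big(2^r|\Cl(K_f)[2]|-2^k\big)\le2^{k+r}\big(1+2^{-n'}+O(1/z)\big)+o(1).\]
Fix $z$ so large that the term $O(1/z)$ is at most $2^{-n'}$. Since $r\ge n'$, we obtain
\[\boxed{\operatorname{Avg}\,|\Cl(K_f)[2]|\le2^k\big(1+3\cdot2^{-n'}\big)+o(1).}\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
Every field in the family has $|\Cl(K_f)[2]|\ge2^k$, and has at least $2^{k+1}$ such classes unless equality holds. By Theorem~\ref{main}, equality holds for a proportion at least $1-3\cdot2^{-n'}-o(1)$ of the family. For these forms the complement of the direct summand $(\Z/2\Z)^k$ has odd order, so $\Cl(K_f)[2^\infty]\cong(\Z/2\Z)^k$.

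This gives $\gg T^{n(n-k)}$ forms, each defining a field of discriminant $\ll T^{n(2n-2)}$. A field of degree $n$ has $O_n(H^2)$ generators whose minimal polynomial has Mahler measure at most $H$, uniformly in the field \cite{Sc}. So we have $\gg T^{n(n-k-2)}$ distinct fields. Consecutive values of $T$ have ratio $\ell^4$, and the stated lower bound follows.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Bh} M. Bhargava, The density of discriminants of quartic rings and fields, \emph{Ann. of Math.} 162 (2005).
\bibitem{BSSS} M. Bhargava, A. Shankar, A. Siad and A. Swaminathan, The existence of infinitely many cubic fields with class group of exact $2$-rank $1$, arXiv:2602.06894.
\bibitem{BR} M. Borovoi and Z. Rudnick, Hardy--Littlewood varieties and semisimple groups, \emph{Invent. Math.} 119 (1995).
\bibitem{CL} H. Cohen and H. W. Lenstra, Jr., Heuristics on class groups of number fields, Lecture Notes in Math. 1068 (1984).
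\bibitem{CM} H. Cohen and J. Martinet, \'Etude heuristique des groupes de classes des corps de nombres, \emph{J. reine angew. Math.} 404 (1990).
\bibitem{DRS} W. Duke, Z. Rudnick and P. Sarnak, Density of integer points on affine homogeneous varieties, \emph{Duke Math. J.} 71 (1993).
\bibitem{EMMV} M. Einsiedler, G. Margulis, A. Mohammadi and A. Venkatesh, Effective equidistribution and property $(\tau)$, \emph{J. Amer. Math. Soc.} 33 (2020).
\bibitem{EM} A. Eskin and C. McMullen, Mixing, counting, and equidistribution in Lie groups, \emph{Duke Math. J.} 71 (1993).
\bibitem{GT} B. Green and T. Tao, The primes contain arbitrarily long arithmetic progressions, \emph{Ann. of Math.} 167 (2008).
\bibitem{GT2} B. Green and T. Tao, The quantitative behaviour of polynomial orbits on nilmanifolds, \emph{Ann. of Math.} 175 (2012).
\bibitem{He} E. Hecke, \emph{Lectures on the theory of algebraic numbers}, Springer, 1981.
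\bibitem{HSV} W. Ho, A. Shankar and I. Varma, Odd degree number fields with odd class number, \emph{Duke Math. J.} 167 (2018).
\bibitem{Ki} Y. Kitaoka, \emph{Arithmetic of quadratic forms}, Cambridge University Press, 1993.
\bibitem{KLP} G. Kuperberg, S. Lovett and R. Peled, Probabilistic existence of regular combinatorial structures, \emph{Geom. Funct. Anal.} 27 (2017).
\bibitem{Ma} G. Malle, On the distribution of class groups of number fields, \emph{Experiment. Math.} 19 (2010).
\bibitem{Mi} J. Milnor, On isometries of inner product spaces, \emph{Invent. Math.} 8 (1969).
\bibitem{MW} C. M\oe glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge University Press, 1995.
\bibitem{Na} S. Nakano, On ideal class groups of algebraic number fields, \emph{J. reine angew. Math.} 358 (1985).
\bibitem{Pe} S. Peluse, On the polynomial Szemer\'edi theorem in finite fields, \emph{Duke Math. J.} 168 (2019).
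\bibitem{PP} S. Peluse and S. Prendiville, Quantitative bounds in the nonlinear Roth theorem, \emph{Invent. Math.} 238 (2024).
\bibitem{Ro} M. Rosen, \emph{Number theory in function fields}, Springer, 2002.
\bibitem{Sc} W. M. Schmidt, Northcott's theorem on heights I. A general estimate, \emph{Monatsh. Math.} 115 (1993).
\bibitem{Se} J.-P. Serre, \emph{Lectures on the Mordell--Weil theorem}, Vieweg, 1989.
\bibitem{SSS} A. Shankar, A. Siad and A. Swaminathan, Counting integral points on symmetric varieties with applications to arithmetic statistics, \emph{Proc. London Math. Soc.} 130 (2025).
\bibitem{S1} A. Siad, Monogenic fields with odd class number Part I: odd degree, preprint, 2020.
\bibitem{S2} A. Siad, Monogenic fields with odd class number Part II: even degree, arXiv:2011.08842.
\bibitem{Sw} A. Swaminathan, A new parametrization for ideal classes in rings defined by binary forms, and applications, arXiv:2011.13578.
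\bibitem{TV} T. Tao and V. Vu, \emph{Additive combinatorics}, Cambridge University Press, 2006.
\bibitem{TZ} T. Tao and T. Ziegler, Concatenation theorems for anti-Gowers-uniform functions and Host--Kra characteristic factors, \emph{Discrete Analysis} (2016).
\bibitem{Wo} M. M. Wood, Parametrization of ideal classes in rings associated to binary forms, \emph{J. reine angew. Math.} 689 (2014).
\end{thebibliography}

\end{document}
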